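# Restriction of discrete series to algebraic subgroups and reduced spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a discrete series representation of a connected semisimple Lie group $G$, and let $H$ be an almost algebraic subgroup, not necessarily reductive. We prove that, if $\pi|_H$ is admissible, every multiplicity in $\pi|_H$ is the Riemann–Roch number of a compact reduced space of the coadjoint orbit of $\pi$. In particular, every constituent is attached to a strongly regular orbit in the image of the moment map. For semisimple $G$, this establishes the two assertions of Duflo's conjecture which describe the branching law.

## Introduction

Let $G$ be a connected real semisimple Lie group with finite centre. Let $H$ be a closed subgroup with finitely many components whose Lie algebra $\mathfrak h$ is algebraic. Let $\pi$ be a discrete series representation of $G$, let $\mathcal O\subset\mathfrak g^*$ be its regular elliptic orbit, and let $p:\mathcal O\to\mathfrak h^*$ be the restriction map.

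One says that $\pi|_H$ is *admissible* if it is a Hilbert sum of irreducible representations with finite multiplicities. The constituents are then discrete series of $H$, since $L^2(G)$ restricts to a multiple of $L^2(H)$. By Duflo [Du], these are the representations $\sigma(f,\chi)$. Here $f\in\mathfrak h^*$ is strongly regular with compact stabilizer $H(f)$, and $\chi$ is a genuine irreducible representation of the metaplectic cover of $H(f)$ with differential $if$.

In particular $\mathfrak h$ must be quasi-reductive. Moreau [Mo] determined when the Iwasawa subalgebra is quasi-reductive, and when it has an open coadjoint orbit. She also began the classification of quasi-reductive parabolic subalgebras, which was completed in [BM] and [DKT]. Branching laws are one of the motivations for these classifications [MY]. Duflo conjectured the following, even for almost algebraic $G$ (see [LOY, Conjecture 1.1]).

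- **(i)** $\pi|_H$ is admissible if and only if $p$ is weakly proper.
- **(ii)** If it is admissible, each constituent is attached to a strongly regular orbit $\Omega\subset p(\mathcal O)$.
- **(iii)** If it is admissible, each multiplicity can be expressed in terms of the reduced space $p^{-1}(\Omega)/H$.

For reductive $H$, assertions (ii) and (iii) are due to Paradan [P2], building on [PV2]. For non-reductive $H$, the published results that I know concern particular families and rest on explicit branching laws. Liu treated the Iwasawa subgroups of Hermitian groups [L1] and the Borel subgroup of $SU(2,1)$ [L2]. Liu, Oshima and Yu treated the parabolic subgroups of $\mathrm{Spin}(N,1)$ [LOY].

The aim of this article is to prove (ii) and (iii) for every $H$. We show that, if $\pi|_H$ is admissible, the reduced spaces are compact and
$$[\pi|_H:\sigma(f,\chi)]=\mathrm{RR}\big(p^{-1}(Hf)/H,\chi\big)\tag{1}$$
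(Theorem 6.2). The right side is the index of a Dirac operator on the reduced space, with the usual interpretation at singular values. We do not treat non-reductive $G$, nor the sufficiency of weak properness in (i).

The proof replaces $H$ by a reductive subgroup $R$, the orbit by a symplectic slice $\mathcal X$, and $\pi$ by a multiplicity space $\mathcal W$. The main point is to compute the character of $\mathcal W$ exactly, by contracting $G$ at infinity along a coadjoint orbit of $H$. This contraction is inspired by the $p$-adic method of Mœglin and Waldspurger [MW] and by the operator calculus of Nelson and Venkatesh [NV]. The passage from characters to multiplicities follows Paradan's localization method [P1]. It uses the stable triviality of $T\mathcal O$, as do Duflo and Vergne [DV].

The first part describes $\mathfrak h$ and its discrete series, and the second defines the right side of (1). The contraction is set up in part 3. In part 4 we use it to prove that the moment map of $\mathcal X$ is proper. The character of $\mathcal W$ is computed in part 5 (Proposition 5.3). The last part proves (1) and makes it explicit for open orbits.

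## 1. Some facts on the structure of $\mathfrak h$

**1.1.** For $f\in\mathfrak h^*$, put $\omega_f=f([\cdot,\cdot])$. Let $\mathcal U$ be the set of $u\in\mathfrak h^*$ such that $\mathfrak h(u)$ has no unipotent radical and $u$ vanishes on $\mathfrak h(u)$. These are the forms of reductive and unipotent type of [DKT] and [MY].

Fix $u\in\mathcal U$ and put $R=H(u)$. The Killing form $\kappa$ of $\mathfrak g$ is nondegenerate on $\mathfrak r$. Let $\mathfrak q$ be the orthogonal of $\mathfrak r$ in $\mathfrak h$. We identify $\mathfrak r^*$ with the annihilator of $\mathfrak q$ in $\mathfrak h^*$, and with $\mathfrak r$ through $\kappa$.

Since $\omega_u$ is nondegenerate on $\mathfrak q$, there is a unique $h'\in\mathfrak q$ with $u([h',\cdot])=u$. It is fixed by $R$. Its hyperbolic Jordan component $h\in\mathfrak h$ is also fixed by $R$ and satisfies the same equation. Writing $t^h=\exp((\log t)h)$, we get
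$$t^{-h}(u+\lambda)=tu+\lambda\qquad(t>0,\ \lambda\in\mathfrak r^*).\tag{2}$$
Let $\mathfrak q_i$ be the eigenspaces of $\operatorname{ad}h$ in $\mathfrak q$. The form $u$ vanishes on $\mathfrak q_i$ for $i\ne1$, and $\omega_u$ pairs $\mathfrak q_i$ with $\mathfrak q_{1-i}$. Put
$$\mathfrak q_-=\bigoplus_{i<1/2}\mathfrak q_i,\qquad \mathfrak m=\bigoplus_{i>1/2}\mathfrak q_i,\qquad U=\exp(\mathfrak q_{1/2}\oplus\mathfrak m),\qquad B=RU.$$
The group $B$ preserves the affine subspace $u+\mathfrak m^\perp$ of $\mathfrak h^*$.

**Lemma 1.1.** *Let $u$ run through representatives of the $H$-orbits in $\mathcal U$.*

*(i) If $E\subset\mathfrak q$ is $h$-stable and $\omega_u$ is nondegenerate on $E$, the Pfaffian of $\omega_{u+\lambda}$ on $E$ does not depend on $\lambda\in\mathfrak r^*$.*

*(ii) The maps $H\times_R\mathfrak r^*\to\mathfrak h^*$, $(g,\lambda)\mapsto g(u+\lambda)$, are open embeddings with disjoint images. In particular $H(u+\lambda)=R(\lambda)$.*

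*(iii) The affine spaces $\Lambda_g=g(u+\mathfrak m^\perp)$, for all these $u$ and all $g\in H/B$, are pairwise disjoint.*

*Proof.* (i) The trace of $h$ on $E$ is $d=\frac12\dim E$. By (2), $\operatorname{Pf}\omega_{tu+\lambda}=t^d\operatorname{Pf}\omega_{u+\lambda}$. The left side is also $t^d\operatorname{Pf}\omega_{u+\lambda/t}$. Let $t\to\infty$.

(ii) By (i) with $E=\mathfrak q$, the maps are local diffeomorphisms. As $\omega_{u+\lambda}(\mathfrak r,\mathfrak q)=0$, we also have $\mathfrak h(u+\lambda)=\mathfrak r(\lambda)$. Suppose that $\lambda$ is regular semisimple and put $f=u+\lambda$. Then $\lambda$ is the unique element of $\mathfrak h(f)$ such that $\kappa(\lambda,\cdot)=f$ on $\mathfrak h(f)$. Thus $f$ determines $\lambda$ and $u$. The disjoint union of our maps is therefore injective on a dense open set. Being a local diffeomorphism, it is injective.

(iii) We use the argument of Gan and Ginzburg [GG]. The map $U\times\mathfrak r^*\to u+\mathfrak m^\perp$, $(n,\lambda)\mapsto n(u+\lambda)$, has bijective differential at $(1,0)$. It intertwines the flows $(n,\lambda)\mapsto(t^hnt^{-h},t\lambda)$ and $f\mapsto t\,t^hf$. As $t\to0$, these contract the two spaces to $(1,0)$ and $u$. So the map is bijective, and (iii) follows from (ii). ∎

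**1.2.** For a symplectic vector space $E$, let $\mathcal F(E)$ be the Heisenberg–Weil representation. Let $\tilde R$ be the metaplectic cover of $R$ defined by $(\mathfrak q,\omega_u)$.

A genuine unitary representation $\mathcal W$ of $\tilde R$ gives a representation $\rho=\mathcal W\otimes\mathcal F(\mathfrak q_{1/2})$ of $B$, in which $\exp Y$ acts by $e^{iu(Y)}$ for $Y\in\mathfrak m$. The metaplectic covers are matched through the Schrödinger model $\mathcal F(\mathfrak q)=L^2(\mathfrak q_-)\otimes\mathcal F(\mathfrak q_{1/2})$. Put $\operatorname{Ind}(u,\mathcal W)=\operatorname{Ind}_B^H\rho$.

The Lie algebra of $B$ is $R$-stable and coisotropic for $\omega_u$, and it is the sum of $\mathfrak h(u)$ and its own unipotent radical. It is thus of *strongly unipotent type*, and Duflo's construction may be carried out with any such subalgebra. We use the following result [Du, Chapter III, in particular Théorème 14].

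**Theorem 1.2 (Duflo).** *The map $(u,\tau)\mapsto\operatorname{Ind}(u,\tau)$ is a bijection from the conjugacy classes of pairs, with $u\in\mathcal U$ and $\tau$ a genuine discrete series of $\tilde R$, onto the discrete series of $H$.*

## 2. Quantization of the reduced spaces

Groups will be replaced by finite covers, without change of notation, whenever half-determinants require it. All Liouville measures are written $\beta$, with the normalization $(\omega/2\pi)^n/n!$.

**2.1.** Let a compact group act on a symplectic space $E$. The Fock model gives $\mathcal F(E)=\operatorname{Sym}E'\otimes(\det E')^{1/2}$, where $E'$ is $E$ with a suitable invariant complex structure. We grade the spinor module $S(E)=\bigwedge E'\otimes(\det E')^{-1/2}$ by parity. Then $\mathcal F(E)\otimes S(E)=1$ as virtual representations.

A *quantum bundle* on a Hamiltonian manifold $(M,\omega,\Phi)$ is an equivariant graded Clifford module which is locally of the form $\mathcal L\otimes S(TM)$. Here $\mathcal L$ has an invariant connection whose equivariant curvature is the scalar given by $\omega$ and $\Phi$. The choice of invariant metrics is immaterial.

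For $s$ in a compact subgroup, let $\nu$ be the normal bundle of $M^s$. The *Atiyah–Bott factor*
$$a_s(x)=\operatorname{tr}(s,\mathcal L_x)/\operatorname{str}(s,S(\nu_x))$$
is a locally constant function on $M^s$, and it is multiplicative. For a real representation $E$ and a small element $Z$ commuting with $s$, put
$$j_s^E(Z)=\Big(\det\nolimits_{E^s}\frac{\sinh(Z/2)}{Z/2}\Big)^{1/2}\Big(\frac{\det_{E/E^s}(1-se^Z)}{\det_{E/E^s}(1-s)}\Big)^{1/2}.$$

The Harish-Chandra parameter of $\pi$ defines a quantum bundle $\mathcal S_{\mathcal O}$ on $\mathcal O$. For elliptic $s\in G$, the character of $\pi$ satisfies
$$j_s^{\mathfrak g}(Z)\,\Theta_\pi(se^Z)=\int_{\mathcal O^s}a_s(x)\,e^{i\langle x,Z\rangle}\,d\beta(x)\tag{3}$$
as generalized functions of $Z$ near $0$ in $\mathfrak g^s$. This is due to Rossmann [Ro] for $s=1$, and to Duflo, Heckman and Vergne [DHV] in general. The constants are the $a_s(x)$ because, on the compact Cartan subalgebra, (3) must reduce to Harish-Chandra's formula $\Theta_\pi=\sum_x\operatorname{tr}\mathcal L_x/\operatorname{str}S(T_x\mathcal O)$, a sum over the fixed points of the torus. The measures in (3) are tempered.

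**2.2.** Let a compact group $L$ act on $M$, and identify $\mathfrak l$ with $\mathfrak l^*$. The vector field $\mathsf v(x)=\Phi(x)\cdot x$ vanishes exactly at the critical points of $|\Phi|^2$. Let $\mathcal Z$ be a compact, open, invariant subset of its zero set. Shifting the Dirac symbol by $\mathsf v$ gives a transversally elliptic symbol near $\mathcal Z$ [At], [P1].

We denote its index by $Q_L(M,\mathcal Z)$, and omit $\mathcal Z$ if it is the whole zero set. Signs are fixed by requiring $Q(E)=\mathcal F(E)$ for the circle action on $E'$. All our manifolds and moment maps are semi-algebraic, so $|\Phi|^2$ has finitely many critical values.

Let $(f,\chi)$ be as in the introduction, and suppose that $p^{-1}(f)$ is compact. Put $\mathfrak t=\mathfrak h(f)$, and embed $\mathfrak t^*$ in $\mathfrak h^*$ by $\kappa$. Near $p^{-1}(f)$, the set $\mathcal Y=p^{-1}(f+\mathfrak t^*)$ is a symplectic submanifold, and $T\mathcal O|_{\mathcal Y}=T\mathcal Y\oplus\mathfrak h/\mathfrak t$. We give it the moment map $p-f$ and the $H(f)$-equivariant quantum bundle
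$$\operatorname{Hom}_{\mathrm{Cl}(\mathfrak h/\mathfrak t)}\big(\chi\otimes S(\mathfrak h/\mathfrak t),\,\mathcal S_{\mathcal O}|_{\mathcal Y}\big).$$

**Definition 2.1.** The integer $\mathrm{RR}(p^{-1}(Hf)/H,\chi)$ is the multiplicity of the trivial representation in $Q_{H(f)}(\mathcal Y,p^{-1}(f))$.

This is the definition used for reductive groups in [P1] and [PV2]. The number is zero if the reduced space is empty. If $f$ is a regular value of $p$, it is the index of the induced Dirac operator on the compact orbifold $p^{-1}(f)/H(f)$.

**2.3.** We recall how $(f,\chi)$ is related to $(u,\tau)$. One has $f=u+\lambda$, with $\lambda\in\mathfrak r^*$ regular and $H(f)=R(\lambda)$ compact. Choose a maximal compact subgroup $L\supset H(f)$ of $R$, with Cartan decomposition $\mathfrak r=\mathfrak l\oplus\mathfrak p$. Put $L'=H(f)L^0$ and $R'=H(f)R^0$.

The Dirac index of the quantum bundle defined by $\chi$ on $L'\lambda$ is an irreducible representation $V$ of $L'$. Use $\omega_\lambda$ to define $S(\mathfrak p)$. By [AS] and Clifford theory, there is a unique discrete series $\tau'$ of $\tilde R'$ with $\tau'\otimes S(\mathfrak p)=V$. Every other discrete series gives, up to sign, a different irreducible representation. Then $\tau=\operatorname{Ind}_{\tilde R'}^{\tilde R}\tau'$ and $\sigma(f,\chi)=\operatorname{Ind}(u,\tau)$.

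An $L$-type occurs in only finitely many discrete series of $\tilde R$, by Harish-Chandra. So, if $\mathcal W$ is a sum of discrete series with finite multiplicities, it has finite $L$-multiplicities, and
$$[\mathcal W:\tau]=[\mathcal W\otimes S(\mathfrak p)\otimes V^*]^{L'}.\tag{4}$$

## 3. Use of a contraction

From now on, $\pi|_H$ is admissible. By Theorem 1.2, the space of $\pi$ is a sum $\bigoplus_u\operatorname{Ind}(u,\mathcal W_u)$, where each $\mathcal W_u$ is a sum, possibly zero, of discrete series with finite multiplicities. Fix $u$, write $\mathcal W=\mathcal W_u$, and let $\mathcal V$ be the space of $\rho$. Fix a maximal compact subgroup $L$ of $R$, with $\mathfrak r=\mathfrak l\oplus\mathfrak p$.

**3.1.** Choose an $L$-stable complement $\mathfrak s$ of $\mathfrak h$ in $\mathfrak g$, and extend $u$ by zero on $\mathfrak s$. Choose an $L$-invariant scalar product for which $\mathfrak l,\mathfrak p,\mathfrak q,\mathfrak s$ are orthogonal. Let $A\ge1$ be an integer, to be fixed in 3.2.

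For $t\geq1$, let $\delta_t$ act by $1$ on $\mathfrak l$, by $t^{-1/2}$ on $\mathfrak p\oplus\mathfrak q$, and by $t^{-A}$ on $\mathfrak s$. Put
$$\pi_t(Z)=e^{-itu(\delta_tZ)}\pi(\exp\delta_tZ),\qquad \pi_t(\varphi)=\int\varphi(Z)\pi_t(Z)\,dZ.$$
The bracket $\delta_t^{-1}[\delta_tZ,\delta_tZ']$ and the cocycle $tu([\delta_tZ,\delta_tZ'])$ are polynomials in $t^{-1/2}$. The central extension they define tends to $\mathfrak l\ltimes(\mathfrak{heis}(\mathfrak q)\oplus\mathfrak p\oplus\mathfrak s)$, with $\mathfrak p\oplus\mathfrak s$ abelian. By the Campbell–Hausdorff formula,
$$\pi_t(Z)\pi_t(Z')=e^{i\gamma_t(Z,Z')}\pi_t(Z*_tZ')\tag{5}$$
on a fixed neighbourhood of $0$, where $\gamma_t$ and $*_t$ are analytic in $(t^{-1/2},Z,Z')$ up to $t=\infty$. Test functions will be supported in a small fixed ball.

Let $(Y_j)$ be an orthonormal basis of $\mathfrak h$. Put
$$D_j^t=\pi(\delta_tY_j)-itu(\delta_tY_j),\qquad q_t(v)=\sum_j\|D_j^tv\|^2.$$
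By (5), $D_j^t\pi_t(\varphi)=\pi_t(\varphi')$, where $\varphi'$ is obtained from $\varphi$ by a first order operator with coefficients bounded in $C^\infty$, uniformly in $t$. This holds for test functions on $\mathfrak g$ and on $\mathfrak h$.

**3.2.** A vector $v$ is a family of $\rho$-equivariant half-densities on the spaces $H/B$, one for each representative in $\mathcal U$. Smooth vectors are smooth sections. For a point $g$ of one of these spaces, put
$$d_t(g)=t^{-1/2}\operatorname{dist}(tu,\Lambda_g).$$
If $Y$ annihilates the direction of $\Lambda_g$, then $\pi(Y)$ acts on the value at $g$ by the scalar $i\langle\Lambda_g,Y\rangle$. Choose such a unit vector $Y$ which realizes the distance. For smooth $v$ we obtain
$$d_t(g)^N\|v(g)\|\le\sum_{j_1,\dots,j_N}\|(D^t_{j_1}\cdots D^t_{j_N}v)(g)\|.\tag{6}$$

For $z\in\mathfrak q_-$, put $g_t(z)=\exp(z/\sqrt t)\,t^{-h}$, viewed in the space attached to $u$. There is $c>0$ such that
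$$d_t(g)\le c\sqrt t\quad\Longrightarrow\quad gB=g_t(z)B\ \text{ with }\ |z|\lesssim d_t(g).\tag{7}$$
Indeed, the map $(z,f)\mapsto e^zf$ from $\mathfrak q_-\times(u+\mathfrak m^\perp)$ to $\mathfrak h^*$ is a local diffeomorphism at $(0,u)$. Apply its inverse to $t^{-1}$ times the point of $\Lambda_g$ nearest to $tu$. This point then lies in some $\Lambda_{g_t(z)}$ with $|z|\lesssim d_t(g)$, and Lemma 1.1(iii) gives (7).

Put $\tilde v_t(z)=c_t\,v(g_t(z))$. Here $c_t$ is the power of $t$ for which the density $\|v\|^2$ becomes $\|\tilde v_t(z)\|^2J(z/\sqrt t)\,dz$, with $J$ smooth and $J(0)=1$. Choose $b\geq1$ such that $c_t^{-1}$ and $\|\operatorname{Ad}t^{\pm h}\|$ are $O(t^b)$. Fix $A>2b$.

We say that a family $(v_t)$ *converges* to $e\in L^2(\mathfrak q_-,\mathcal V)$ if the functions $\widetilde{(v_t)}_t$ tend to $e$ locally in $L^2$ and $\|v_t\|\to\|e\|$. The same definition applies along a sequence $t_n\to\infty$. Every $e$ is such a limit, and scalar products pass to the limit.

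The space $L^2(\mathfrak q_-,\mathcal V)$ carries the representation $\varpi=\mathcal W\otimes\mathcal F(\mathfrak q)$ of $L\ltimes\operatorname{Heis}(\mathfrak q)$, given by
$$(\varpi(l)e)(z)=\rho(l)e(l^{-1}z),\qquad(\varpi(Y)e)(z)=e^{iu([Y_{\mathfrak m},\,z-Y_-/2])}\rho(\exp Y_{1/2})\,e(z-Y_-).\tag{8}$$
We let $\mathfrak p\oplus\mathfrak s$ act trivially.

**Lemma 3.1.** *Let $v_t\to e$. Then $\pi(l)v_t\to\varpi(l)e$ for $l\in L$. Moreover $\pi_t(Y)v_t\to\varpi(Y)e$, locally uniformly in $Y$, for $Y\in\mathfrak p\oplus\mathfrak q$ and for small $Y\in\mathfrak h$.*

*Proof.* The assertion for $l$ holds because $l$ commutes with $h$. For the others, unitarity allows us to assume that $e$ is continuous with compact support and that $\widetilde{(v_t)}_t=e$. Let $Y\in\mathfrak p\oplus\mathfrak q$, and write
$$\exp(-Y/\sqrt t)\exp(z/\sqrt t)=\exp(z_t/\sqrt t)\exp(-Y_t/\sqrt t),\qquad z_t\in\mathfrak q_-,\ Y_t\in\operatorname{Lie}B.$$
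Then $z_t\to z-Y_-$ and $Y_t\to Y-Y_-$. Applying $tu$ to the Campbell–Hausdorff expansions of both sides gives
$$\sqrt t\,u(Y_t-Y)=\tfrac12u([Y,z])+\tfrac12u([Y_t,z_t])+o(1)\longrightarrow u([Y_{\mathfrak m},z-Y_-/2]).$$
Up to a modular factor tending to $1$, the value of $\pi_t(Y)v_t$ at $z$ in our chart is
$$e^{-i\sqrt tu(Y)}\rho\big(\exp(t^{-1/2}\operatorname{Ad}(t^h)Y_t)\big)e(z_t).$$
The $\mathfrak m$-component of $Y_t$ contributes the scalar $e^{i\sqrt tu(Y_t)}$, and its $\mathfrak r$-component disappears in the limit. This gives (8). The case of small $Y\in\mathfrak h$ follows from (5). ∎

**Lemma 3.2.** *Let $t_n\to\infty$, and let $v_n$ be smooth vectors with $\|v_n\|^2+q_{t_n}(v_n)$ bounded. Then a subsequence of $(v_n)$ converges.*

*Proof.* By (6) and (7), the mass of $v_n$ outside $\{g_{t_n}(z):|z|\le r\}$ is $O(r^{-2})$ for large $n$. It remains to prove compactness on a ball $|z|\le r$.

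For $\zeta\in\mathfrak q_-$, the derivative $\partial_\zeta\tilde v_t(z)$ is the value in the chart of $-\pi(Y)v$, with $Y=t^{-1/2}\zeta+O(t^{-1})$. For $X\in\mathfrak l\oplus\mathfrak q_{1/2}$, the vector $\rho(X)\tilde v_t(z)$ is the value of $\pi(Y)v$, with $Y=\operatorname{Ad}(\exp(z/\sqrt t))\delta_tX$.

In both cases $\delta_t^{-1}Y$ and $tu(Y)$ are bounded, since $u$ vanishes on $\mathfrak q_-$, $\mathfrak q_{1/2}$, $\mathfrak l$ and $[\mathfrak h,\mathfrak l]$. So all these derivatives of our sequence are bounded in $L^2$ on the ball.

The Laplacian of $\mathfrak l\oplus\mathfrak q_{1/2}$ on $\mathcal V$ is the sum of the Casimir of $L$ and a harmonic oscillator which commutes with it. It has compact resolvent, because $\mathcal W$ has finite $L$-multiplicities. Rellich's theorem concludes the proof. ∎

**3.3.** Put $\|v\|_k^2=\sum_D\|Dv\|^2$, where $D$ runs through the words of length at most $k$ in an orthonormal basis of $\mathfrak g$. Call a family $(y_t)$ *tame* if $\|y_t\|_k=O(t^{b(k+1)})$ for every $k$.

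**Lemma 3.3.** *The limits of tame families are dense in $L^2(\mathfrak q_-,\mathcal V)$.*

*Proof.* Let $v$ be a smooth vector of $\pi$, and let $w=v(1)\in\mathcal V$ be the value of its $u$-component. The family $v'_t=c_t^{-1}\pi(t^{-h})v$ is tame. In our chart it is the function
$$z\mapsto v\big(\exp(t^{-1/2}\operatorname{Ad}(t^h)z)\big).$$
This tends to the constant $w$ locally uniformly. The eigenvalues of $h$ on $\mathfrak q_-$ are less than $1/2$, so it is also bounded for $|z|\lesssim t^\epsilon$, for some fixed $\epsilon\in(0,\frac12)$.

Let $\varphi$ be a test function on $\mathfrak h$. The family $y_t=\pi_t(\varphi)v'_t$ is tame. By the computation in Lemma 3.1, it tends locally uniformly to the continuous function $\varpi(\varphi)w$ defined by (8). By (6) and 3.1,
$$(1+d_t(g))^N\|y_t(g)\|\lesssim_N\int_{\operatorname{supp}\varphi}\|(\pi_t(Y)v'_t)(g)\|\,dY.$$

On the region $d_t\le t^\epsilon$, the right side is bounded in our chart, by (7). So $y_t$ is $O((1+|z|)^{-N})$ there. Outside this region, the $L^2$-norm of $y_t$ is $O(t^{-N\epsilon}\|v'_t\|)$, which tends to $0$ for large $N$. Hence $y_t\to\varpi(\varphi)w$.

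By Lemma 3.1, the closure of the space of limits of tame families is stable under translations and under multiplication by the characters of $\mathfrak q_-$. It is therefore $L^2(\mathfrak q_-,\mathcal V')$ for a closed subspace $\mathcal V'$. This subspace contains $(\varpi(\varphi)w)(0)$. Letting $\varphi$ tend to the Dirac mass, we see that it contains $w$.

Finally, a vector of $\mathcal V$ orthogonal to all the $v(1)$ is orthogonal to all values of all smooth vectors, by translation. It is therefore zero, and $\mathcal V'=\mathcal V$. ∎

For a tame family and bounded $Z\in\mathfrak g$, we have $\|\pi(\exp t^{-A}Z)y_t-y_t\|=O(t^{2b-A})\to0$. By density, Lemma 3.1 extends to all small $Z\in\mathfrak g$. Thus $v_t\to e$ implies $\pi_t(\varphi)v_t\to\varpi(\varphi)e$ for every test function $\varphi$ on $\mathfrak g$.

## 4. Properness of the moment map

**4.1.** Put $\mathcal X=p^{-1}(u+\mathfrak r^*)$. By Lemma 1.1(i), this is a closed symplectic submanifold of $\mathcal O$, with an orthogonal decomposition $T_x\mathcal O=T_x\mathcal X\oplus\mathfrak q\cdot x$. The group $R$ acts on it with moment map $\mu=p-u$.

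For $x\in\mathfrak g^*$, put $x_t=(x-tu)\circ\delta_t$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Choose $n_0$ such that $\langle x\rangle^{-n_0}$ is integrable on $\mathcal O$. Since $\langle x\rangle\lesssim t^A\langle x_t\rangle$, the integral of $\langle x_t\rangle^{-n_0}$ over $\mathcal O$ is $O(t^{An_0})$.

**Lemma 4.1.** *Let $\mathcal D$ be an open semi-algebraic subset of a smooth real variety, with the measure defined by a rational form of top degree. Let $F_1,F_2$ be rational functions which are $\geq1$ on $\mathcal D$, and let $\operatorname{vol}(r_1,r_2)$ be the measure of $\{F_1\le r_1,\ F_2\le r_2\}$. Then $\operatorname{vol}(2r_1,2r_2)\lesssim\operatorname{vol}(r_1,r_2)$ for all large $r_1,r_2$.*

*Proof.* Resolve singularities on a compactification. Up to a null set, $\mathcal D$ is then covered by finitely many cubes $(0,1)^n$ on which $F_1$, $F_2$ and the density are monomials times functions bounded above and below. In logarithmic coordinates, it suffices to show that
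$$I(r_1,r_2)=\int_{y\in\mathbb R_+^n,\ \alpha_i\cdot y\le r_i}e^{\gamma\cdot y}\,dy\qquad(\alpha_1,\alpha_2\in\mathbb N^n)$$
satisfies $I(r_1+1,r_2+1)\lesssim I(r_1,r_2)$ for large $r_1,r_2$.

Subtract $1$ from each coordinate of $y$ which is $\geq1$. Either $\alpha_i\cdot y$ decreases by at least $1$, or it is at most the sum of the coordinates of $\alpha_i$. So this operation maps the larger polyhedron into the smaller one. It is a bounded translation on each of $2^n$ pieces, and the claim follows. ∎

**4.2.** We can now use admissibility.

**Proposition 4.2.** *The map $\mu:\mathcal X\to\mathfrak r^*$ is proper.*

*Proof.* Fix $k\geq1$ such that $(2k-\dim\mathfrak g)A>e_0:=2b(k+1)+An_0$.

*First step.* For each $\eta>0$, all smooth $v$ and all large $t$ satisfy
$$\|v\|^2\le\eta\,q_t(v)+O_\eta(t^{2b(k+1)})\|v\|_{-k}^2,$$
where $\|\cdot\|_{-k}$ is the dual norm. Otherwise there are $t_n\to\infty$ and unit vectors $v_n$ with $q_{t_n}(v_n)\le1/\eta$ and $t_n^{b(k+1)}\|v_n\|_{-k}\to0$. By Lemma 3.2, a subsequence converges to a unit vector. That vector is orthogonal to all limits of tame families, which contradicts Lemma 3.3.

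Apply this inequality to the vectors $Dv$, for the words $D$ of length at most $k$. The commutators $[D_j^t,D]$ are bounded combinations of such words. After changing $\eta$, we get for large $t$
$$\|v\|_k^2\le\eta\sum_j\|D_j^tv\|_k^2+O_\eta(t^{2b(k+1)})\|v\|^2.\tag{9}$$

*Second step.* Let $\varphi\geq0$ be smooth, of integral $1$, and supported in the unit ball of $\mathfrak g$. Write $\varphi_\epsilon(Z)=\epsilon^{-\dim\mathfrak g}\varphi(Z/\epsilon)$, and put $T=\pi_t(\varphi_\epsilon)$. Put
$$\mathsf m_t=\int_{\mathcal O\cap\{\langle x_t\rangle\le1/\epsilon\}}|x|^{2k}d\beta,\qquad\mathsf n_t=\int_{\mathcal O}|x|^{2k}(1+\epsilon\langle x_t\rangle)^{-N}d\beta.$$
Apply Lemma 4.1 on $(1,\infty)\times\mathcal O$ to the functions $t$ and $\langle x_t\rangle^2$, and sum over dyadic shells. For a fixed large $N$, we obtain
$$\int_1^{t_1}\mathsf n_t\,dt\lesssim\int_1^{t_1}\mathsf m_t\,dt,\tag{10}$$
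uniformly for large $t_1$ and small $\epsilon$.

By (3) with $s=1$, for any test function $\psi$,
$$\operatorname{tr}\Big(\sum_DD^*D\,\pi_t(\psi)\Big)=\int_{\mathcal O}\int\psi(Z)e^{i\langle x_t,Z\rangle}P(\delta_tZ,x)\,dZ\,d\beta(x).$$
Here $P(Z,x)$ is obtained by applying an invariant differential operator to $e^{i\langle x,Z\rangle}/j_1^{\mathfrak g}(Z)$. It is analytic in $Z$ and polynomial of degree $2k$ in $x$, with leading term $|x|^{2k}$ at $Z=0$.

By (5), $TT^*=\pi_t(\psi_\epsilon)$, where $\psi=\varphi*\check\varphi+O(\epsilon)$ in $C_c^\infty$, uniformly in $t$. Note that $|x|$ is bounded below on $\mathcal O$. The inner integral for $TT^*$ is therefore
$$|x|^{2k}|\hat\varphi(\epsilon x_t)|^2+O\big((\epsilon|x|^{2k}+|x|^{2k-1})(1+\epsilon\langle x_t\rangle)^{-N}\big).$$
We have $|\hat\varphi|\ge\frac12$ on the unit ball, and $|x|^{2k-1}\le\epsilon|x|^{2k}+\epsilon^{1-2k}$. Writing $\|T\|_k^2=\sum_D\|DT\|_{\rm HS}^2$, we obtain
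$$\|T\|_k^2\ge\tfrac14\mathsf m_t-O(\epsilon)\mathsf n_t-O_\epsilon(t^{An_0}).$$
The same formula gives $\|D_j^tT\|_k^2\lesssim\epsilon^{-2}\mathsf n_t$ and $\|T\|_{\rm HS}^2=O_\epsilon(t^{An_0})$.

Apply (9), with $\eta=\epsilon^3$, to the images under $T$ of an orthonormal basis, and sum. This gives $\mathsf m_t\lesssim\epsilon\,\mathsf n_t+O_\epsilon(t^{e_0})$. By (10), for every sufficiently small $\epsilon$,
$$\int_1^{t_1}\mathsf m_t\,dt=O_\epsilon(t_1^{e_0+1}).\tag{11}$$

*Third step.* Suppose that $\mu$ is not proper. Some semi-algebraic set $\{x\in\mathcal X:|\mu(x)|\le r\}$ then has an unbounded connected component $\Gamma$. The set $t^{-h}\Gamma$ is connected and unbounded, and contains a point of norm $O(t^b)$. For large $t$ it therefore contains a point $x$ of norm $t^A$. By (2), $x_t$ is bounded.

The points $e^Zx$ with $|Z|\le t^{-A}$ lie at bounded distance from $x$. They form a set of measure $\gtrsim t^{-A\dim\mathfrak g}$, because $\beta$ is the image of a Haar measure of $G$. Hence $\mathsf m_t\gtrsim t^{(2k-\dim\mathfrak g)A}$ for small $\epsilon$ and large $t$. This contradicts (11). ∎

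The group $R$ acts properly on $\mathcal O$, and the fibres of $\mu$ are compact. So $R(\mu(x))$ is compact for every $x\in\mathcal X$. In particular $\mu(x)$ is elliptic, and $\kappa(\mu(x),\mu(x))\le0$. Thus $|\mu_{\mathfrak p}|\lesssim|\mu_{\mathfrak l}|$, and *the moment map $\mu_{\mathfrak l}$ of $L$ is proper as well*. By the Łojasiewicz inequality, $|x|$ is bounded on $\mathcal X$ by a power of $\langle\mu_{\mathfrak l}(x)\rangle$.

## 5. The character of the multiplicity space

**5.1.** The forms $\omega_{u+\lambda}$ on $\mathfrak q$ are all nondegenerate. We can therefore define a quantum bundle on $\mathcal X$ by $\mathcal S_{\mathcal O}|_{\mathcal X}=\mathcal S_{\mathcal X}\otimes S(\mathfrak q)$. For $s\in L$, we have $a_s^{\mathcal O}=a_s^{\mathcal X}a_s^{\mathfrak q}$ on $\mathcal X^s$. The moment map of $L\ltimes\operatorname{Heis}(\mathfrak q)$ on $\mathfrak q$ is
$$\iota(Y)=\tfrac12(Y\cdot Y\cdot u)|_{\mathfrak l}+(Y\cdot u)|_{\mathfrak q}.$$

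**Lemma 5.1.** *The images of $\beta_{\mathcal O^s}$ under $x\mapsto x_t$ give mass $O(r^N)$ to the ball of radius $r\geq1$, uniformly in $t$. The images of $a_s\beta_{\mathcal O^s}$ converge, as tempered distributions, to the image of $a_s^{\mathcal X}\beta_{\mathcal X^s}\times a_s^{\mathfrak q}\beta_{\mathfrak q^s}$ under $(x',Y)\mapsto\mu_{\mathfrak l}(x')+\iota(Y)$.*

*Proof.* Consider the coordinates
$$x=\exp(Y/\sqrt t)\,t^{-h}x',\qquad Y\in\mathfrak q^s,\quad x'\in\mathcal X^s,\quad |Y|/\sqrt t\ \text{small}.$$
By Lemma 1.1(i) and (ii), the measure $\beta_{\mathcal O^s}$ becomes $J_s(Y/\sqrt t)\,d\beta(Y)\,d\beta(x')$, with $J_s$ smooth and $J_s(0)=1$. Also $a_s(x)=a_s(x')$. Taking $t=1$, we see that the volume of $\{|\mu_{\mathfrak l}|\le r\}$ in $\mathcal X^s$ grows at most polynomially.

Suppose that $|x_t|\le r\le c\sqrt t$, with $c$ small. Then $p(x)/t$ is within $r/\sqrt t$ of $u$. So $x$ has the above form, with $|Y|\lesssim r$ and $|\mu(x')|\lesssim r\sqrt t$. Expand
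$$p(x)=\exp(Y/\sqrt t)\,(tu+\mu(x')).$$
Since $Y\cdot u$ vanishes on $\mathfrak l$, we find $|\mu_{\mathfrak l}(x')|\lesssim r^2$. This proves the bound for $r\le c\sqrt t$. For $r\geq c\sqrt t$ it follows from temperedness, because $|x|\lesssim rt^A\lesssim r^{2A+1}$.

The same expansion, together with $A>b$, shows that $x_t\to\mu_{\mathfrak l}(x')+\iota(Y)$ uniformly on compact sets of $(x',Y)$. The convergence follows. ∎

**Lemma 5.2.** *For test functions $\varphi,\psi$ on $\mathfrak g$ and $s\in L$, the operators $\varpi(\varphi)$ and $\varpi(\psi)$ are Hilbert–Schmidt, and*
$$\operatorname{tr}\big(\pi_t(\varphi)\pi_t(\psi)\pi(s)\big)\longrightarrow\operatorname{tr}\big(\varpi(\varphi)\varpi(\psi)\varpi(s)\big).$$
*The $L$-multiplicities of $\mathcal W$ grow at most polynomially.*

*Proof.* By (3), (5) and Lemma 5.1, $\|\pi_t(\varphi)\|_{\rm HS}$ is bounded by a $C^N$-norm of $\varphi$, uniformly in $t$. By 3.3 and Fatou's lemma, so is $\|\varpi(\varphi)\|_{\rm HS}$.

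Take for $\varphi$ an approximate identity of width $\epsilon$. Then $\varpi(\varphi)$ is close to the identity on the tensor product of the Fock vacuum with the $L$-types of $\mathcal W$ of size at most $c/\epsilon$. The total dimension of these types is therefore bounded by a power of $1/\epsilon$.

Choose an orthonormal basis $(e_i)$ of $L^2(\mathfrak q_-,\mathcal V)$ and families $y_{i,t}\to e_i$. Let $P_{n,t}$ be the orthogonal projection onto the span of $y_{1,t},\dots,y_{n,t}$. Given $\eta>0$, Lemma 3.2 shows by contradiction that, for $n$ and $t$ large and all smooth $v$,
$$\|(1-P_{n,t})v\|^2\le\eta\,(\|v\|^2+q_t(v)).$$
The operators $D_j^t\pi_t(\varphi)$ are bounded in Hilbert–Schmidt norm. So $\|(1-P_{n,t})\pi_t(\varphi)\|_{\rm HS}^2\lesssim\eta$.

Up to $O(\sqrt\eta)$, the trace in the statement is thus the trace of the compression by $P_{n,t}$. By 3.3, the latter tends to $\sum_{i\le n}\langle\varpi(\varphi)\varpi(\psi)\varpi(s)e_i,e_i\rangle$. Let $n\to\infty$ and $\eta\to0$. ∎

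**5.2.** By Lemma 5.2, $\mathcal W$ has a character $\Theta_{\mathcal W}$, which is a generalized function on $L$.

**Proposition 5.3.** *For every $s\in L$, one has, near $0$ in $\mathfrak l^s$,*
$$j_s^{\mathfrak g/\mathfrak q}(X)\,\Theta_{\mathcal W}(se^X)=\int_{\mathcal X^s}a_s^{\mathcal X}(x)\,e^{i\langle\mu(x),X\rangle}\,d\beta(x).\tag{12}$$

*Proof.* Consider the generalized function $\Theta_t(Z)=\operatorname{tr}(\pi(s)\pi_t(Z))$ near $0$ in $\mathfrak g$. For small $Z'\in(1-s)\mathfrak g$ and $Z\in\mathfrak g^s$, formula (5) gives
$$\pi_t(Z')\pi(s)\pi_t(Z)\pi_t(-Z')=e^{i\gamma'_t(Z',Z)}\pi(s)\pi_t(\Psi_t(Z',Z)).$$
The differential of $\Psi_t$ at the origin is $(Z',Z)\mapsto(s^{-1}-1)Z'+Z$. So $\Psi_t$ is a diffeomorphism near $0$, uniformly for $t\in[1,\infty]$. Moreover $e^{i\gamma'_t}\,\Theta_t\circ\Psi_t$ does not depend on $Z'$. Hence $\Theta_t$ converges as soon as its restriction to $\mathfrak g^s$ converges, and restriction commutes with this limit.

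By (3), the restriction is $j_s^{\mathfrak g}(\delta_tZ)^{-1}\int_{\mathcal O^s}a_se^{i\langle x_t,Z\rangle}d\beta$. Let $X$ and $Y$ be the components of $Z$ in $\mathfrak l^s$ and $\mathfrak q^s$. By Lemma 5.1, the restriction converges to
$$j_s^{\mathfrak g}(X)^{-1}\Big(\int_{\mathcal X^s}a_s^{\mathcal X}e^{i\langle\mu,X\rangle}d\beta\Big)\Big(a_s^{\mathfrak q}\int_{\mathfrak q^s}e^{i\langle\iota,X+Y\rangle}d\beta\Big).\tag{13}$$

By Lemma 5.2 and (5), the limit of $\Theta_t$ agrees with the character of $\varpi$ on convolution products of test functions. These span a dense subspace, so the two coincide. Thus (13) equals
$$\Theta_{\mathcal W}(se^X)\,\Theta_{\mathcal F(\mathfrak q)}(s\exp(X+Y)).$$

By Mehler's formula, the last factor of (13) is $j_s^{\mathfrak q}(X)\,\Theta_{\mathcal F(\mathfrak q)}(s\exp(X+Y))$. Integrating this factor against a test function of $Y$ gives a smooth function of $X$. It is nonzero at $0$ for a suitable test function. Dividing by it, we obtain (12). ∎

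## 6. Computation of the multiplicities

**6.1.** Fix $(f,\chi)$ with $f=u+\lambda$, and use the notation of 2.3. Put $M=\mathcal X\times(L'\lambda)^-$, where the second factor has the opposite symplectic form and the quantum bundle of index $V^*$. The moment map $\Phi(x,\lambda')=\mu_{\mathfrak l}(x)-\lambda'$ is proper and semi-algebraic. So the zero set of $\mathsf v$ is compact.

**Lemma 6.1.** *One has $\mathcal W\otimes V^*=Q_{L'}(M)$.*

*Proof.* We compare characters near each $s\in L'$. Let $I_s(X)$ be the equivariant form on $M^s$ which occurs in the equivariant index theorem for the twisted Dirac operator. It is the product of $a_s\,e^{i\langle\Phi,X\rangle+\omega/2\pi}$ with a multiplicative characteristic form of $TM$, whose constant term is $1$.

We have $T\mathcal X\oplus\mathfrak q\oplus\mathfrak g(x)\simeq\mathfrak g$ and $T(L'\lambda)\oplus\mathfrak l(\lambda')\simeq\mathfrak l$. The two bundles of stabilizers are equivariantly flat, since their fibres are abelian. So $I_s$ is cohomologous to
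$$I'_s(X)=a_s\,e^{i\langle\Phi,X\rangle+\omega/2\pi}\big/\big(j_s^{\mathfrak g/\mathfrak q}(X)\,j_s^{\mathfrak l}(X)\big).$$
By (12) and the index theorem on $L'\lambda$, the character of $\mathcal W\otimes V^*$ at $se^X$ is $\int_{M^s}I'_s(X)$.

Give $M$ the metric induced by $\mathfrak g^*\times\mathfrak l^*$. Let $\theta=(\mathsf v,\cdot)$, and let $\phi(x)\in\mathfrak l^*$ be defined by $\langle\phi(x),X\rangle=\theta(X\cdot x)$. Its equivariant differential is normalized as $d_X\theta=i\langle\phi,X\rangle+c\,d\theta$, with $c$ a constant. Let $\kappa_r$ be a cutoff function of $|\Phi|/r$, equal to $1$ for $|\Phi|\le r$ and to $0$ for $|\Phi|\ge2r$.

We apply the index formula for transversally elliptic symbols [BV], [PV1]. The Chern character of our symbol is a Thom form of the graph of $\mathsf v$ times characteristic forms, and the Liouville one-form restricts to this graph as $\theta$, up to sign. Integrating along the fibres, we get, for a fixed large $r$,
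$$Q_{L'}(M)(se^X)=\int_{M^s}I_s(X)\Big(\kappa_r-c\,d\kappa_r\wedge\theta\int_0^\infty e^{\tau\,d_X\theta}\,d\tau\Big).\tag{14}$$
The factor in parentheses is equivariantly closed with compact support. We may therefore replace $I_s$ by $I'_s$. By Stokes' theorem, the resulting integral does not change when $r$ increases.

Pair (14) with a test function of $X$, and let $r\to\infty$. The first term tends to $\int_{M^s}I'_s$. The second is an integral of a form which is polynomial in $\tau$, multiplied by a Schwartz function of $\Phi+\tau\phi$. Since $(\phi,\Phi)=|\mathsf v|^2$, we have
$$|\Phi+\tau\phi|\ge|\Phi|+\tau|\mathsf v|^2/|\Phi|.$$
On $\{r\le|\Phi|\le2r\}$, the forms involved, the volume and $|\mathsf v|^{-1}$ are bounded by powers of $r$, by semi-algebraicity. So the second term tends to $0$. ∎

**6.2.** We now prove the formula announced in the introduction.

**Theorem 6.2.** *Suppose that $\pi|_H$ is admissible, and let $\sigma(f,\chi)$ be a discrete series of $H$. Then $p^{-1}(Hf)/H$ is compact, and*
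$$[\pi|_H:\sigma(f,\chi)]=\mathrm{RR}\big(p^{-1}(Hf)/H,\chi\big).$$
*In particular, if $\sigma(f,\chi)$ occurs in $\pi|_H$, the strongly regular orbit $Hf$ is contained in $p(\mathcal O)$.*

*Proof.* The fibre $p^{-1}(f)=\mu^{-1}(\lambda)$ is compact by Proposition 4.2. By (4) and Lemma 6.1, the multiplicity is $[Q_{L'}(M)\otimes S(\mathfrak p)]^{L'}$.

We compute it with the localization formulas of [P1] and [PV3]. They are deduced from the excision, multiplicativity and induction properties of the index [At], which hold for any compact group, connected or not.

*First step: removing $\mathfrak p$.* Let $\mathcal N=\mu^{-1}(\mathfrak l^*)$. For $x\in\mathcal N$, the stabilizer of $\mu(x)$ is compact, so $\operatorname{ad}\mu(x)$ is invertible on $\mathfrak p$. Hence $\mu_{\mathfrak p}$ vanishes transversally along $\mathcal N$, and $\mathcal N$ is symplectic with normal bundle $\mathfrak p\cdot x\simeq\mathfrak p$. The normal derivative of $\mu_{\mathfrak p}$ is skew-symmetric and invertible, so it is equivariantly homotopic to the identity.

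Put $M'=\mathcal N\times(L'\lambda)^-$, and write $\mathcal S_{\mathcal X}|_{\mathcal N}=\mathcal S_{\mathcal N}\otimes S(\mathfrak p)$. The grading of $\mathcal S_{\mathcal N}$ is the symplectic one near $\mu^{-1}(\lambda)$, which is all we shall need. Deform the virtual bundle $S(\mathfrak p)$ by Clifford multiplication by $\mu_{\mathfrak p}$. Since $\mathsf v$ is tangent to $M'$, the Thom isomorphism gives
$$Q_{L'}(M)\otimes S(\mathfrak p)=Q_{L'}(M').$$

*Second step: the nonzero critical values.* The zero set of $\mathsf v$ on $M'$ is a finite disjoint union of sets $\mathcal Z_\xi=L'\cdot(M'^{\xi}\cap\Phi^{-1}(\xi))$, with $\xi\in\mathfrak l$. Let $\xi\ne0$. Let $\nu$ be the normal bundle of $M'^{\xi}$, with the complex structure for which the weights of $\xi$ are positive.

The localization formula says that $Q_{L'}(M',\mathcal Z_\xi)$ is induced from the centralizer $L'_\xi$. The inducing representation is, up to signs, the localized index on $M'^{\xi}$ of the Dirac symbol twisted by
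$$\mathcal L\otimes(\det\nu)^{1/2}\otimes\operatorname{Sym}\nu\otimes\textstyle\bigwedge(\mathfrak l/\mathfrak l_\xi)_{\mathb C}.$$
The element $\xi$ is central in $L'_\xi$ and acts trivially on $M'^{\xi}$. For a real representation $E$, let $n(E)$ be the sum of the positive eigenvalues of $-i\xi$ on $E_{\mathbb C}$. Every weight of $\xi$ on the above bundle is at least
$$|\xi|^2+\tfrac12n(TM')-n(\mathfrak l).$$
The stable trivializations used in Lemma 6.1 give
$$n(TM')=n(\mathfrak g/\mathfrak q)-n(\mathfrak p)+n(\mathfrak l)=n(\mathfrak g/\mathfrak h)+2n(\mathfrak l).$$
So all these weights are positive. By Frobenius reciprocity, $[Q_{L'}(M',\mathcal Z_\xi)]^{L'}=0$.

*Third step: the zero level.* We have $M'=L'\times_{H(f)}\mathcal N$. A neighbourhood of $\mu^{-1}(\lambda)$ in $\mathcal N$ consists of the points $e^Zy$, with $y\in\mathcal Y$ and $Z$ small in the orthogonal of $\mathfrak t$ in $\mathfrak l$. The component of $\Phi$ in that orthogonal is $[Z,\lambda]$ to first order.

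The symbol near $\mathcal Z_0$ is thus induced from the product of the symbol on $\mathcal Y$ with the Bott symbol of $\mathfrak l/\mathfrak t$. This gives the cross-section formula (compare [PV2]):
$$Q_{L'}(M',\mathcal Z_0)=\operatorname{Ind}_{H(f)}^{L'}Q_{H(f)}(\mathcal Y,p^{-1}(f)).$$
The bundle on $\mathcal Y$ is that of Definition 2.1, because $S(\mathfrak h/\mathfrak t)=S(\mathfrak q)\otimes S(\mathfrak p)\otimes S(\mathfrak l/\mathfrak t)$. Taking invariants proves the formula. The last assertion follows, since an empty reduced space has Riemann–Roch number zero. ∎

**6.3.** Suppose finally that $H(f)$ is finite, so that the orbit of $f$ is open. Then $\mathfrak r=0$ and $\mathcal X=p^{-1}(f)$, and (12) gives the following explicit formula.

**Corollary 6.3.** *If $\pi|_H$ is admissible and $H(f)$ is finite, then*
$$[\pi|_H:\sigma(f,\chi)]=\frac1{|H(f)|}\sum_{s\in H(f)}\overline{\operatorname{tr}\chi(s)}\int_{p^{-1}(f)^s}a_s^{\mathcal X}\,d\beta.$$

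A connected subgroup of an Iwasawa subgroup $AN$ has no nontrivial compact subgroup. If it is algebraic and the restriction is admissible, each multiplicity is therefore the symplectic volume of the reduced space. This contains Liu's formula for the restriction of holomorphic discrete series to $AN$ [L1].

## References

- [At] M. F. Atiyah, *Elliptic operators and compact groups*, Lecture Notes in Math. 401, 1974.
- [AS] M. F. Atiyah, W. Schmid, *A geometric construction of the discrete series for semisimple Lie groups*, Invent. Math. 42 (1977).
- [BM] K. Baur, A. Moreau, *Quasi-reductive (bi)parabolic subalgebras in the reductive Lie algebras*, arXiv:0812.4275.
- [BV] N. Berline, M. Vergne, *L'indice équivariant des opérateurs transversalement elliptiques*, Invent. Math. 124 (1996).
- [Du] M. Duflo, *Théorie de Mackey pour les groupes de Lie algébriques*, Acta Math. 149 (1982).
- [DHV] M. Duflo, G. Heckman, M. Vergne, *Projection d'orbites, formule de Kirillov et formule de Blattner*, Mém. Soc. Math. France 15 (1984).
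- [DKT] M. Duflo, M. S. Khalgui, P. Torasso, *Algèbres de Lie quasi-réductives*, arXiv:1106.1730.
- [DV] M. Duflo, M. Vergne, *Kirillov's formula and Guillemin–Sternberg conjecture*, C. R. Math. Acad. Sci. Paris 349 (2011).
- [GG] W. L. Gan, V. Ginzburg, *Quantization of Slodowy slices*, Int. Math. Res. Not. (2002).
- [L1] G. Liu, *Duflo's conjecture for the branching to the Iwasawa $AN$-subgroup*, arXiv:1207.5071.
- [L2] G. Liu, *Restriction des séries discrètes de $SU(2,1)$ à un sous-groupe exponentiel maximal et à un sous-groupe de Borel*, arXiv:1208.0992.
- [LOY] G. Liu, Y. Oshima, J. Yu, *Restriction of irreducible unitary representations of $\mathrm{Spin}(N,1)$ to parabolic subgroups*, arXiv:2010.01026.
- [MW] C. Mœglin, J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes $p$-adiques*, Math. Z. 196 (1987).
- [Mo] A. Moreau, *Indice et décomposition de Cartan d'une algèbre de Lie semi-simple réelle*, arXiv:math/0506206.
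- [MY] A. Moreau, O. Yakimova, *Coadjoint orbits of reductive type of seaweed Lie algebras*, arXiv:1101.0902.
- [NV] P. Nelson, A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021).
- [P1] P.-É. Paradan, *Localization of the Riemann–Roch character*, J. Funct. Anal. 187 (2001).
- [P2] P.-É. Paradan, *Kirillov's orbit method: the case of discrete series representations*, Duke Math. J. 168 (2019).
- [PV1] P.-É. Paradan, M. Vergne, *Index of transversally elliptic operators*, Astérisque 328 (2009).
- [PV2] P.-É. Paradan, M. Vergne, *Equivariant Dirac operators and differentiable geometric invariant theory*, Acta Math. 218 (2017).
- [PV3] P.-É. Paradan, M. Vergne, *Witten non abelian localization for equivariant K-theory, and the $[Q,R]=0$ theorem*, Mem. Amer. Math. Soc. 261 (2019).
- [Ro] W. Rossmann, *Kirillov's character formula for reductive Lie groups*, Invent. Math. 48 (1978).
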